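# CLASS NUMBERS OF QUADRATIC EXTENSIONS OF TOTALLY REAL FIELDS MODULO $\ell$

Claude

*Autonomous unpublished manuscript*

## 1. INTRODUCTION

Let $\ell$ be an odd prime. Answering a question of Chowla, Hartung [Ha] deduced from Kronecker's relations that infinitely many imaginary quadratic fields have class number prime to $\ell$. In its general form, the question concerns quadratic extensions $K$ of a number field $F$, with prescribed behavior at finitely many places. We answer it for every totally real $F$.

Ono and Skinner [O-S] placed such questions in the theory of half-integral weight modular forms, and proved indivisibility of coefficients for all but finitely many $\ell$. Modular forms later gave quantitative results for imaginary [K-O] and real [O], [By] quadratic fields. Wiles [W] imposed local conditions on imaginary quadratic fields, subject to congruence restrictions on the primes involved. Naito [N] and Hoàng [Ho] treated CM extensions under further hypotheses. For $\ell=3$ one can instead count cubic extensions [D-W].

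Two obstacles have limited the modular method. First, it sees class numbers through critical $L$-values. If some real places of $F$ split in $K$ and others do not, then $L(s,\chi_{K/F})$ has no critical values. Second, the relevant form must be known to be nonzero modulo $\ell$, which amounts to knowing one example in advance. This accounts for the witness hypothesis in [Ho], and for the non-emptiness hypothesis in the work of Lecouturier and Maire [L-M] on real quadratic fields.

In §2 we remove both obstacles and obtain:

**Corollary 1.** *Let $F$ be a totally real field and $\ell$ an odd prime. Choose a quadratic étale $F_v$-algebra $K_v$ at every real place and at finitely many finite places. There are infinitely many quadratic extensions $K/F$ with these completions for which $h_K/h_F$ is prime to $\ell$.*

For $F=\mathbb Q$ this removes the restrictions from Wiles' theorem and gives its analogue for real quadratic fields. It also reaches fields which are neither totally real nor CM.

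**Corollary 2.** *Let $n$ be a power of $2$ with $n\geq 2$, or an even integer with $2\le n\le 36$. For every odd prime $\ell$ and every signature in degree $n$, infinitely many number fields of that signature have class number prime to $\ell$. In any other even degree, the same holds for all but finitely many $\ell$.*

The method also controls units. A number field is *$\ell$-rational* if the Galois group of its maximal pro-$\ell$ extension unramified outside $\ell$ is a free pro-$\ell$ group. Such a field satisfies Leopoldt's conjecture at $\ell$.

**Corollary 3.** *For every odd prime $\ell$ and every signature in degree $2^a$, $a\ge1$, there are infinitely many $\ell$-rational fields of that signature in which $\ell$ splits completely.*

The main estimate of [L-M], previously unconditional when $p=2\ell+1$, now holds in general.

**Corollary 4.** *Let $\ell\ge5$ and $p\equiv1\pmod\ell$ be primes. There are $\gg\sqrt X/\log X$ real quadratic fields of discriminant below $X$ in which $p$ splits, the class number is prime to $\ell$, and the fundamental unit is not an $\ell$th power modulo the primes above $p$.*

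Here is the plan. We integrate torsion cohomology classes over Kudla–Millson cycles [K-M], and obtain a $q$-series whose coefficients are class numbers times regulators modulo $\ell^m$. We show that such series satisfy a Sturm bound. Suppose that the series vanishes identically. For each suitable prime $\mathfrak p$ we then construct a secondary series, whose coefficients involve the class group modulo $\mathfrak p$. The vanishing of the first series forces the secondary one to satisfy a Sturm bound *independent of $\mathfrak p$*. Chebotarev's theorem provides a $\mathfrak p$ which violates this bound.

## 2. RESULTS

Throughout, $F$ is totally real, $\mathbb A$ is its ring of finite adeles, and $\ell$ is an odd prime. For a quadratic extension $K/F$, let $T$ be the torus of elements of norm one. Write $T_v=T(F_v)$, let $T^c=\prod T_v^c$ be the maximal compact subgroup of $T(\mathbb A)$, and put $E_K=T(F)\cap T^c$.

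Let $C_K$ be the $\ell$-part of $T(F)\backslash T(\mathbb A)/T^c$. The inclusion of $T$ in $K^\times$ and the map $y\mapsto y/\bar y$ show that $C_K$ is the minus part of the $\ell$-class group of $K$. Thus
$$|C_K|=\ell^{\nu(K)},\qquad \nu(K):=\operatorname{ord}_\ell(h_K/h_F).$$

**Definition 1.** *A **family** $\mathcal K$ is the set of quadratic extensions with prescribed completions at the real places and at a finite set $\Sigma$ of finite places. A **local character** is a continuous homomorphism $T_v^c\to\mathbb Z/\ell^m$ for some $v\in\Sigma$.*

A local character gives a character of $T^c$ for each $K\in\mathcal K$, well defined up to sign. Let $R$ be the set of real places which split in the family, and put $r=|R|$. The group $E_K$ has rank $r$.

**Theorem 1.** *Let $\mathcal K$ be a family, and let $\lambda_1,\dots,\lambda_s$, with $0\le s\le r$, be linearly independent local characters with values in $\mathbb Z/\ell$. There are infinitely many $K\in\mathcal K$ such that $\nu(K)=0$ and the $\lambda_i$ remain linearly independent on $E_K$.*

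*Proof.* We may shrink the family, so we assume that it is ramified at two places $v_1,v_2\nmid2\ell$ of $\Sigma$. Then no $K\in\mathcal K$ lies in $F(\mu_\ell)$ or contains $\mu_\ell$.

Until the last part of the proof, $\lambda=(\lambda_1,\dots,\lambda_r)$ denotes any $r$ local characters with values in $\mathbb Z/\ell^m$. For a basis $u_1,\dots,u_r$ of $E_K$ modulo torsion, put
$$I(K):=\ell^{\nu(K)}\det\big(\lambda_i(u_j)\big)_{1\le i,j\le r}\in\mathbb Z/\ell^m .$$
An empty determinant is $1$.

Suppose that $\mathfrak p\notin\Sigma$ splits in $K$ and that $N\mathfrak p\equiv1\pmod{\ell^m}$. Fix a homomorphism $\lambda_0:F_{\mathfrak p}^\times\to\mathbb Z/\ell^m$ which is surjective on units, and view it on $T_{\mathfrak p}\cong F_{\mathfrak p}^\times$. Let $E_{K,\mathfrak p}$ be the group of elements of $T(F)$ which are units away from $\mathfrak p$, with basis $u_0,\dots,u_r$ modulo torsion. Put
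$$I_{\mathfrak p}(K):=\big|C_K/\operatorname{im}T_{\mathfrak p}\big|\cdot\det\big(\lambda_i(u_j)\big)_{0\le i,j\le r}.$$
We write $\doteq$ for equality up to a unit.

Let $C_{K,\lambda}$ be the $\ell$-part of $T(F)\backslash T(\mathbb A)/\ker\lambda$. Through $y\mapsto y/\bar y$ it corresponds to a class field $H_K/K$, on whose Galois group $\operatorname{Gal}(K/F)$ acts by $-1$. If $\mathfrak p$ splits completely in $H_K$, then some element of $E_{K,\mathfrak p}$ has valuation prime to $\ell$ and is killed by $\lambda_1,\dots,\lambda_r$. Consequently

$$(1)\qquad I_{\mathfrak p}(K)\ \text{is a multiple of}\ I(K)\ \text{if}\ \mathfrak p\ \text{splits completely in}\ H_K .$$

**Lemma 1.** *Let $K_1\in\mathcal K$ have torus $T$, and let $\mathcal F\subset\mathcal K\setminus\{K_1\}$ be finite. Let $c\in C_{K_1,\lambda}$ and $a\in T(F)\setminus T(F)^\ell$. Infinitely many primes $\mathfrak p$ satisfy:*

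(i) *$\mathfrak p$ splits completely in $K_1(\mu_{\ell^m})$ and in $H_K$ for every $K\in\mathcal F$.*

(ii) *A generator of $T_{\mathfrak p}/T^c_{\mathfrak p}$ has class $c$, and $\lambda_0(a)$ is a unit.*

*Proof of Lemma 1.* Let $F'$ be the compositum of $K_1(\mu_{\ell^m})$ and the fields in $\mathcal F$. It is abelian over $F$, so $F'\cap H_{K_1}=K_1$. The element $a$ is not an $\ell$th power in $K_1$. Since $\mu_\ell\not\subset K_1$, it is not one in $F'$ either.

Consider the three abelian $\ell$-extensions of $F'$ generated by $H_{K_1}$, by $a^{1/\ell}$, and by the $H_K$ with $K\in\mathcal F$. The group $\operatorname{Gal}(F'/F)$ acts on their composition factors by $\chi_{K_1}$, by $\omega\chi_{K_1}$, and by the $\chi_K$, where $\omega$ is the cyclotomic character modulo $\ell$. These three sets of characters are disjoint, because $\omega$ is odd and all the fields have the same behavior at infinity. The extensions are therefore independent, and Chebotarev's theorem applies.

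Q.E.D. Lemma 1

Apply this to the elements $a\in E_K\setminus E_K^\ell$. By Nakayama's lemma, for each $K$,

$$(2)\qquad \text{the characters }\lambda_0\text{ at primes outside any finite set generate }\operatorname{Hom}(E_K,\mathbb Z/\ell^m).$$

*The generating series.* Let $B/F$ be the quaternion division algebra ramified at the real places outside $R$, at $v_1$, and at $v_2$ if parity requires it. Choose $\eta\in F$ positive at $R$ and negative at the other real places. On the space $V$ of elements of $B$ of trace zero, put $Q(w)=\eta w^2$. This form has signature $(2,1)$ at $R$ and $(3,0)$ at the other real places. Let $G=SO(V)=B^\times/F^\times$. If $Q(w)=\delta\gg0$, the stabilizer of $w$ is the torus $T$ of
$$K_\delta:=F(\sqrt{\eta\delta}).$$

At each $v\in R$ choose one sheet of $\{Q=-1\}\subset V_v$. Let $X$ be the product of these sheets, and $\Gamma$ its stabilizer in $G(F)$. For $w\ne0$ let $X_w$ be the set of $z\in X$ orthogonal to $w$. It is empty unless $Q(w)\gg0$. In that case it is a flat of dimension and codimension $r$, cooriented by the functions $\langle z_v,w\rangle$.

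Let $E\Gamma$ be a contractible free $\Gamma$-complex. Choose singular $r$-cocycles $\tau_w$ on $E\Gamma\times X$ which vanish on simplices avoiding $X_w$, represent the Thom classes, and satisfy $\tau_{\gamma w}=\gamma\tau_w$. They exist, and are unique up to equivariant relative coboundaries, by the Thom isomorphism on the quotient by the stabilizer of $w$.

Let $\mathcal O$ be a valuation ring of $\overline{\mathbb Q}\subset\mathbb C$ above $\ell$. Put $A=\mathcal O/\ell^m$ and $\mathcal S=C_c^\infty(V(\mathbb A),A)$. For a singular simplex $\sigma$ and $f\in\mathcal S$, the sum
$$\sum_{Q(w)=\delta}f(w)\tau_w(\sigma)$$
is finite, since the contributing $w$ are bounded lattice vectors. It defines a cocycle on $C_*(E\Gamma\times X)\otimes_\Gamma\mathcal S$. Hence every $\xi\in H_r(\Gamma,\mathcal S)$ has coefficients $c(\xi,\delta)\in A$, and we put
$$\Theta(\xi):=\sum_{\delta\gg0}c(\xi,\delta)\,q^{\operatorname{Tr}\delta}.$$

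We next choose local data. Let $S\supset\Sigma$ be a finite set of finite places containing those dividing $2\ell$ or the different, and those where $\eta$ is not a unit. Fix a maximal order of $B$. For $v\notin S$, let $\Lambda_v\cong M_2(\mathcal O_{F_v})^{\operatorname{tr}=0}$ be the resulting lattice in $V_v$. Let $U_v$ be its stabilizer and $\phi_v$ its characteristic function.

For $v\in S$, choose $w_v^*\in V_v$ with $\delta_v^*=Q(w_v^*)\neq0$. If $v\in\Sigma$, we require $\delta_v^*$ to give the prescribed completion. Let $T_v^c$ be the maximal compact subgroup of the stabilizer of $w_v^*$. For $v\ne v_1$, let $U_v$ be the product of $T_v^c$ and a principal congruence subgroup of a $T^c_v$-stable lattice. We take that subgroup so small that the $\lambda_i$ extend trivially across it. Let $U_{v_1}$ be compact, open and torsion-free. Note that $T_{v_1}$ has pro-order prime to $\ell$.

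Choose $n\geq 1$ with $-1\notin1+\mathfrak p_v^n$ for all $v\in S$. For $v\in S$ let $\phi_v$ be the characteristic function of the compact open set $(1+\mathfrak p_v^n)U_vw_v^*$. Put $\phi=\bigotimes\phi_v$ and $U=\prod U_v$. Call $\delta\gg0$ *admissible* if $\delta\in\delta_v^*(1+\mathfrak p_v^n)^2$ for all $v\in S$. Then $K_\delta\in\mathcal K$.

We shall use $n$ to isolate single coefficients. Call $\delta$ *reduced* if its valuations outside $S$ are $0$ or $1$ and the ratios of its real conjugates are at most a fixed constant. If $n$ is large in terms of that constant, then:

(3) *If $\delta$ is reduced and admissible, no other admissible element of $\delta F^{\times2}$ which is integral outside $S$ has the same trace.*

Indeed, if $\delta y^2$ is such an element, then $y^2-1$ is integral, has bounded conjugates, and is divisible by $\prod_{v\in S}\mathfrak p_v^n$.

The space $Y=\Gamma\backslash(X\times G(\mathbb A)/U)$ is a closed oriented manifold of dimension $2r$. Each $\lambda_i:U\to A$ defines a covering of $Y$, hence a class in $H^1(Y,A)$. Let $\alpha\in H^r(Y,A)$ be the product of these classes. For $U$-invariant $f\in\mathcal S$, let $\xi(f)$ be the image of
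$$[Y]\cap\alpha\in H_r(Y,A)=H_r(\Gamma,A[G(\mathbb A)/U])$$
under $gU\mapsto gf$. For $v\notin S$ and $Q(w)=\delta$, put
$$O_v(f_v,\delta):=\sum_{g\in T_v\backslash G_v/U_v}f_v(g^{-1}w)\,[T_v^c:T_v\cap gU_vg^{-1}].$$
We have $O_v(\phi_v,\delta)=0$ if $v(\delta)<0$. If $v(\delta)$ is $0$ or $1$, every integral vector of norm $\delta$ is $U_v$-conjugate to a companion matrix, and $O_v(\phi_v,\delta)$ is $1$ or $2$ respectively.

**Lemma 2.** *Let $f=\bigotimes f_v$ be $U$-invariant, with $f_v=\phi_v$ for $v\in S$ and for almost all $v$. Then $c(\xi(f),\delta)=0$ unless $\delta$ is admissible, in which case*
$$c(\xi(f),\delta)\doteq I(K_\delta)\prod_{v\notin S}O_v(f_v,\delta).$$

*Proof of Lemma 2.* The first assertion is clear. An admissible $\delta$ is the norm of some $w\in V$ by the Hasse–Minkowski theorem. All such vectors are $\Gamma$-conjugate, by Witt's theorem and weak approximation for $T$. Put $T^+=T(F)\cap\Gamma$. By the defining property of the Thom class, the coefficient is, up to sign, the integral of $f(g^{-1}w)\alpha$ over $T^+\backslash(X_w\times G(\mathbb A)/U)$.

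The $T(\mathbb A)$-orbit of $gU$ contributes the compact abelian Lie group
$$Z_D=T^+\backslash(X_w\times T(\mathbb A)/D),\qquad D=T(\mathbb A)\cap gUg^{-1}.$$
At $v\in S$ only one orbit meets the support, and we may take $g_v^{-1}w$ proportional to $w_v^*$. Thus $D_v=T_v^c$ for $v\in S\setminus\{v_1\}$, and the factors of $\alpha$ restrict to the classes defined by the characters $\pm\lambda_i$ of $D$.

Enlarge $D_v$ to $T_v^c$ for all $v\notin S$, obtaining $D^*$. The covering $Z_D\to Z_{D^*}$ has degree $[D^*:D]$, and $\alpha$ is pulled back along it. This gives the factors $O_v$. The number of components of $Z_{D^*}$ has $\ell$-part $\ell^{\nu(K_\delta)}$. Each component is $X_w/(T^+\cap D^*)$, and $T^+\cap D^*$ has index prime to $\ell$ in $E_{K_\delta}$. On each of them the integral of $\alpha$ is the same determinant.

Q.E.D. Lemma 2

*Congruences with modular forms.* The class $\alpha$ need not lift to characteristic zero, so the modularity theorem of [K-M] does not apply to it. We use modular symbols in a larger quadratic space.

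Let $\mathcal V$ be a rational quadratic space of dimension greater than $2r$ and Witt index $r\ge1$, and let $y$ be a nonzero linear form on it. Consider a simplicial complex $\mathcal B$ whose vertices are the isotropic vectors $e$ with $y(e)\ne0$, each repeated any positive number of times, possibly infinite. Its simplices are the finite sets of mutually orthogonal vertices. A *frame* consists of vertices $e_1,e_1',\dots,e_r,e_r'$ with $\langle e_i,e_i'\rangle=1$ and all other products zero. The join of the $r$ pairs is an $(r-1)$-sphere in $\mathcal B$.

**Lemma 3.** *The reduced homology of $\mathcal B$ vanishes below degree $r-1$, and in degree $r-1$ it is generated by frames.*

*Proof of Lemma 3.* Send a simplex to its span. By Quillen's fiber lemma, $\mathcal B$ is homotopy equivalent to the poset of totally isotropic subspaces on which $y\ne0$. This is a subcomplex of the Tits building. A cycle in it lies in finitely many chambers $D_j$, on whose lines $y$ is nonzero.

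For each $j$, consider the chambers $C$ opposite to $D_j$ such that $y$ is nonzero on all $2r$ lines of the apartment through $C$ and $D_j$. They form a Zariski open set. To see that it is nonempty, take hyperbolic pairs $e_i,e_i'$ adapted to $D_j$. For $u$ orthogonal to $e_1$ and $e_1'$, apply the isometry
$$e_1\mapsto e_1,\qquad e_1'\mapsto e_1'-u-Q(u)e_1,\qquad x\mapsto x+\langle x,u\rangle e_1\quad(x\perp e_1,e_1').$$
It preserves $D_j$. Since $y(e_1)\ne0$, a general $u$ makes $y$ nonzero on all $2r$ vectors.

The flag variety is irreducible and its rational points are dense, so one rational $C$ works for all $j$. The union of the resulting apartments lies in our subcomplex and contains the cycle. After the open chambers $D_j$ are removed, this union contracts to $C$, as in the proof of the Solomon–Tits theorem [A-B, Theorem 4.73]. Its reduced homology is therefore generated by these apartments.

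Q.E.D. Lemma 3

For $\mathfrak p\notin S$ above the rational prime $p$, put $\mathcal S_{\mathfrak p}=C_c^\infty(V_{\mathfrak p},A)$. Let $\psi$ be the standard character of $\mathbb Q_p$ composed with the trace. Let $\mathcal W_{\mathfrak p}$ be the group generated by multiplication by $\psi(Q(w))$ and by the self-dual Fourier transform. It commutes with $G_{\mathfrak p}$ and fixes $\phi_{\mathfrak p}$. A superscript $\mathfrak p$ means that the component at $\mathfrak p$ is omitted.

**Lemma 4.** *There are constants $N_0$ and $t_0$, depending on $\phi$ but not on $\mathfrak p$, with the following property. Let $\mathfrak p\nmid N_0$, and let $\xi$ be represented by a cycle $\sum_i\sigma_i\otimes g_i\phi^{\mathfrak p}\otimes f_i$, with $g_i\in G(\mathbb A^{\mathfrak p})$ and $f_i\in\mathcal S_{\mathfrak p}$.*

(i) *If $\Theta(\xi)=0$, then $\Theta(W\xi)=0$ for all $W\in\mathcal W_{\mathfrak p}$.*

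(ii) *If $\Theta(W\xi)=\Theta(\xi)\ne0$ for all $W\in\mathcal W_{\mathfrak p}$, then $\Theta(\xi)$ has a nonzero term of exponent at most $t_0$.*

*Proof of Lemma 4.* We use two standard facts about forms $\Psi$ of integral weight $k$ on $\Gamma(M)$ with algebraic coefficients.

(F1) If $\gamma\in SL_2(\mathbb Z)$ is trivial modulo the $\ell$-part of $M$, then the least valuation of a coefficient is the same for $\Psi$ and $\Psi|\gamma$ [D-R, VII.3.12].

(F2) If $\Psi$ has coefficients in $\mathcal O$ and nonzero reduction, that reduction has order in $q$ at most $k[SL_2(\mathbb Z):\Gamma(M)]/12$ [St].

The rational space $(V,\operatorname{Tr}Q)$ has $r$ negative directions. Choose a positive definite integral lattice $L$ such that
$$\mathcal V=(V,\operatorname{Tr}Q)\oplus L_{\mathbb Q}\oplus(\mathbb Q^2,\,y^2+y'^2)$$
has Witt index $r$ and even dimension $2k$. We write $Q$ also for its quadratic form. The group $\Gamma$ acts on the first summand and fixes the coordinate $y$. Choose $N_0$ divisible by $4\ell$, by the primes below $S$, and by the discriminant of $L$. Require also that $\Gamma(N_0)$ fix $\phi\otimes1_L\otimes1_{\mathbb Z^2}$ in the Weil representation. It then fixes all $G(\mathbb A)$-translates of this function.

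Lift the $f_i$ to $\mathcal O$-valued functions. For a large prime $N$, put
$$\Phi_i=g_i\phi^{\mathfrak p}\otimes f_i\otimes1_L\otimes1_{(1/N,0)+\mathbb Z^2}.$$
Let $\theta_L$ and $\theta_N$ be the theta series of the last two factors. Both have leading coefficient $1$, and $\theta_N$ has weight one on $\Gamma(4N^2)$. We shall construct a form $\Psi_N$ of weight $k$ with

$$(4)\qquad \Psi_N\equiv\Theta(\xi)\,\theta_L\theta_N\pmod{\ell^m}.$$

If $r=0$, it is a sum of theta series of $\mathcal V$. Suppose that $r\geq1$.

A frame $\mathfrak a$ gives coordinates $w=\sum(x_je_j+x_j'e_j')+u$, with $u$ in a positive definite complement. There is a linear map $\Phi\mapsto\mathcal E_{\mathfrak a}(\Phi)$ to holomorphic forms of weight $k$, equivariant for the Weil representation, such that

$$(5)\qquad \mathcal E_{\mathfrak a}(\Phi)=\sum_{w:\ \text{all }x_jx_j'>0}\ \prod_j\operatorname{sgn}(x_j)\ \Phi(w)\,q^{Q(w)}$$

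whenever $\Phi$ vanishes on the hyperplanes $x_j=0$ and $x_j'=0$. Indeed, for one hyperbolic plane, a partial Fourier transform turns the Weil representation into the linear action of $SL_2$. Summing the transformed function against $(c\tau+d)^{-1}$ gives Hecke's holomorphic Eisenstein series of weight one [He], whose expansion is (5) up to a constant factor. In general one multiplies $r$ of these by a theta series of the complement.

Take $\mathcal B$ with vertices $(\gamma,e)$, $\gamma\in\Gamma$, so that its ordered chains are free $\mathbb Z[\Gamma]$-modules. By Lemma 3 there is an equivariant augmented chain map $\rho:C_*(E\Gamma\times X)\to C_*(\mathcal B)$ in degrees at most $r-1$, and
$$\rho\,\partial\sigma_i=\sum_{\mathfrak a}n_{i,\mathfrak a}\,\mathfrak a+\partial b_i,\qquad n_{i,\mathfrak a}\in\mathbb Z.$$
Only finitely many vectors $e$ occur in these equations, and each has $y(e)\ne0$. So for all large $N$, the number $\langle w,e\rangle$ has $N$-adic valuation $-1$ whenever $\Phi_i(w)\ne0$. These numbers are nonzero and have bounded denominators.

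Let $\mathcal X\supset X$ be the space of negative $r$-planes in $\mathcal V_{\mathbb R}$. Its submanifolds $\mathcal X_w$ have Thom cocycles $\tau_w$ as before. Since $\phi_{v_1}(0)=0$, those which occur meet $X$ transversally. Hence the coefficient of $q^t$ on the right of (4) is

$$(6)\qquad \sum_i\sum_{Q(w)=t}\Phi_i(w)\,\tau_w(\iota\sigma_i),$$

where $\iota:C_*(E\Gamma\times X)\to C_*(E\Gamma\times\mathcal X)$ is the inclusion. We may replace $\iota$ by any equivariant augmented chain map, since all are equivariantly homotopic.

Let $|\cdot|_z$ be the majorant of $\langle\ ,\ \rangle$ at $z\in\mathcal X$, and put $\mathcal H_e=\{z:|e|_z<\varepsilon\}$. These horoballs are convex. Those belonging to a simplex of $\mathcal B$ have a common point, so their union is contractible. The acyclic carrier theorem gives an equivariant augmented chain map $h:C_*(\mathcal B)\to C_*(E\Gamma\times\mathcal X)$ carried by these unions. Choose $\iota$ extending $h\rho$.

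On $\mathcal X_w$ we have $|\langle w,e\rangle|\le\sqrt{2t}\,|e|_z$. For small $\varepsilon$, the $\mathcal X_w$ in (6) therefore avoid our finitely many horoballs. It follows that $\tau_w(\iota\sigma_i)$ is the linking number of $\mathcal X_w$ with $\sum n_{i,\mathfrak a}h(\mathfrak a)$.

Within these horoballs, $h(\mathfrak a)$ is homologous to a large sphere $\sum|\log s_j|=\text{constant}$ in the flat
$$\{\operatorname{span}(s_je_j-s_j^{-1}e_j')_{1\le j\le r}:\ s_j>0\},$$
because the two have the same carrier. The flat meets $\mathcal X_w$ exactly when all $x_jx_j'>0$. It then does so once, with sign $\prod\operatorname{sgn}(x_j)$ if $\mathfrak a$ is suitably oriented. Thus (4) holds for $\Psi_N=\sum n_{i,\mathfrak a}\mathcal E_{\mathfrak a}(\Phi_i)$, which does not depend on $t$.

The level of $\Psi_N$ divides $N_0N^2p^a$ for some $a$. An element $\gamma\in\Gamma(N_0N^2)$ acts on the $\Phi_i$ only at $p$. All their components there except $f_i$ are characteristic functions of self-dual lattices, so $\gamma$ acts through some $W\in\mathcal W_{\mathfrak p}$. Every $W$ acts on the $f_i$ in this way, since $\Gamma(N_0N^2)$ is dense in $SL_2(\mathbb Z_p)$. The same frames and the same $N$ serve for $W\xi$. Therefore

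$$(7)\qquad \Psi_N|\gamma\equiv\Theta(W\xi)\,\theta_L\theta_N\pmod{\ell^m}.$$

Part (i) follows from (4), (7) and (F1).

For (ii), take a second large prime $N'$. Then $\Psi_N\theta_{N'}\equiv\Psi_{N'}\theta_N$. Apply $\gamma\in\Gamma(N_0N'^2)$, use (F1) and (7) for $N'$, and cancel $\theta_{N'}$. We obtain

$$(8)\qquad \Psi_N|\gamma\equiv\Theta(\xi)\,\theta_L\cdot(\theta_N|\gamma)\pmod{\ell^m}.$$

Let $\pi$ be a coefficient of $\Psi_N$ of least valuation. It is not divisible by $\ell^m$. The cosets of $\Gamma(N_0N^2p^a)$ in $\Gamma(N_0)$ have representatives $\gamma_1,\dots,\gamma_d$ in $\Gamma(N_0N'^2)$. The product $\prod_j(\Psi_N|\gamma_j)/\pi$ has weight $kd$ on $\Gamma(N_0)$, and has nonzero reduction by (F1). By (8), the order of this reduction is at least $d$ times that of $\Theta(\xi)$. Now (F2) gives (ii), with $t_0=k[SL_2(\mathbb Z):\Gamma(N_0)]/12$.

Q.E.D. Lemma 4

**Lemma 5.** *If $I(K)\ne0$ for one $K\in\mathcal K$, then $I(K)\ne0$ for infinitely many.*

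*Proof of Lemma 5.* Otherwise we may shrink $\mathcal K$ until exactly one field $K_0=K_{\delta_0}$ has $I(K_0)\neq0$. Choose $S$ so that $\delta_0$ is a unit outside $S$, take $\delta_v^*=\delta_0$, and take $n$ as in (3). Choose $\mathfrak p\nmid N_0$ inert in $K_0$ with $\kappa=N\mathfrak p\equiv1\pmod\ell$, and let $\varpi$ be a uniformizer.

Let $f$ be the characteristic function of $\{u\in\Lambda_{\mathfrak p}:u^2\equiv1\bmod\mathfrak p\}$. These vectors have split stabilizers, so $\Theta(\xi(\phi^{\mathfrak p}\otimes f))=0$ by Lemma 2. By Lemma 4(i), the same holds for the Fourier transform $\hat f$.

The function $\hat f$ is supported on $\varpi^{-1}\Lambda_{\mathfrak p}$. For $w\in\Lambda_{\mathfrak p}$ with reduction $\bar w$,
$$\kappa^3\hat f(w/\varpi)=\sum_{u\bmod\mathfrak p,\ u^2\equiv1}\psi(\langle u,w\rangle/\varpi)=\begin{cases}\kappa^2+\kappa&\text{if }\bar w=0,\\ \kappa&\text{if }\bar w\ne0,\ \bar w^2=0,\\ 0&\text{if }\bar w^2\text{ is a nonsquare.}\end{cases}$$
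The first two cases hold because $a^2+bc=1$ has $\kappa$ solutions for each $c\ne0$, and $2\kappa$ for $c=0$. In the third, write $u=a\bar w+u'$ with $u'\perp\bar w$. Then $u'^2=1-a^2\bar w^2$ is never zero, so the number of $u'$ is independent of $a$.

It follows that only elements of $\delta_0F^{\times2}$ integral outside $S$ contribute. Since $T_{\mathfrak p}$ is compact, $O_{\mathfrak p}(\hat f,\delta_0)$ is a sum over all vertices of the Bruhat–Tits tree. The fixed vertex gives the first case, its $\kappa+1$ neighbors give the second, and the others give zero. Thus $O_{\mathfrak p}(\hat f,\delta_0)=2(\kappa+1)/\kappa^2$ is a unit. By Lemma 2 and (3), the coefficient of $q^{\operatorname{Tr}\delta_0}$ is nonzero, a contradiction.

Q.E.D. Lemma 5

We now construct the secondary series.

**Lemma 6.** *Suppose that $I(K)=0$ for all $K\in\mathcal K$. Let $\mathfrak p\nmid N_0$ satisfy $N\mathfrak p\equiv1\pmod{\ell^m}$. There is a class $\xi_{\mathfrak p}$, of the kind in Lemma 4, such that:*

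(i) *$\Theta(W\xi_{\mathfrak p})=\Theta(\xi_{\mathfrak p})$ for all $W\in\mathcal W_{\mathfrak p}$.*

(ii) *$c(\xi_{\mathfrak p},\delta)=0$ unless $\delta$ is admissible and integral at $\mathfrak p$, and $\mathfrak p$ splits in $K_\delta$. In that case*
$$c(\xi_{\mathfrak p},\delta)\doteq I_{\mathfrak p}(K_\delta)\prod_{v\notin S\cup\{\mathfrak p\}}O_v(\phi_v,\delta).$$

*Proof of Lemma 6.* Let $\mathcal T$ be the tree of $G_{\mathfrak p}=PGL_2(F_{\mathfrak p})$. Its finitely supported $A$-valued cochains give an exact sequence

$$(9)\qquad 0\to C^0\to C^1\to\mathrm{St}\to0.$$

Let $J\subset U_{\mathfrak p}$ be the standard Iwahori subgroup, fixing the oriented edge $\mathbf e_0$. For an $A[G_{\mathfrak p}]$-module $P$, Shapiro's lemma gives an exact sequence

$$(10)\qquad P^{U_{\mathfrak p}}\to\operatorname{Ext}^1(\mathrm{St},P)\to H^1(J,P)^-\xrightarrow{\ \mathrm{cor}\ }H^1(U_{\mathfrak p},P).$$

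The minus sign denotes the part on which reversal of $\mathbf e_0$ acts by $-1$.

The group $\Gamma$ acts freely on $X\times\mathcal T\times G(\mathbb A^{\mathfrak p})/U^{\mathfrak p}$. Let $M$ be the compact quotient. Its part over the vertices is $Y$, and the $\lambda_i$ define $\alpha$ on all of $M$. Give each $X\times\mathbf e$ the coefficient $[\mathbf e]\in\mathrm{St}$. This defines $[M]\in H_{2r+1}(M,\mathrm{St})$, whose image under the connecting map of (9) is $\pm[Y]$.

For $\epsilon\in\operatorname{Ext}^1(\mathrm{St},\mathcal S_{\mathfrak p})$, apply its connecting map to $[M]\cap\alpha$, and then apply $gU^{\mathfrak p}\mapsto g\phi^{\mathfrak p}$. We obtain a class $\xi[\epsilon]\in H_r(\Gamma,\mathcal S)$, additive in $\epsilon$ and of the kind in Lemma 4. If $\epsilon$ comes from $f\in\mathcal S_{\mathfrak p}^{U_{\mathfrak p}}$, then $\xi[\epsilon]=\pm\xi(\phi^{\mathfrak p}\otimes f)$. All coefficients of that class vanish, by Lemma 2 and our hypothesis. Hence

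(11) *the coefficients of $\xi[\epsilon]$ depend only on the image of $\epsilon$ in $H^1(J,\mathcal S_{\mathfrak p})$.*

For a single $\delta$, the same construction and conclusion apply with $\mathcal S_{\mathfrak p}$ replaced by $C_c^\infty(\Omega)$, where $\Omega=\{Q=\delta\}\subset V_{\mathfrak p}$.

We need a test for the vanishing of a locally constant cocycle $b$ of $J$ or $U_{\mathfrak p}$, with values in either function space:

(12) *$b$ is a coboundary if $b(s)(w)=0$ whenever $s=\operatorname{diag}(\zeta,1)$, with $\zeta\neq1$ of $\ell$-power order, and $w=\operatorname{diag}(y,-y)$.*

These $s$, together with $1$, form a Sylow $\ell$-subgroup of either group, and these $w$ are their fixed vectors. So the hypothesis says that for every $w$, the homomorphism $g\mapsto b(g)(w)$ vanishes on the stabilizer of $w$. By compactness it vanishes on the stabilizer of a small lattice coset about $w$, on which every $b(g)$ is constant. By Shapiro's lemma, $b$ is a coboundary over the orbit of that coset. Finitely many such compact open sets cover the support of $b$, which proves (12).

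Let $\Lambda,\Lambda'$ be the self-dual lattices at the ends of $\mathbf e_0$. Define a cocycle on $J$ by
$$\beta\begin{pmatrix}a&b\\c&d\end{pmatrix}=\lambda_0(a/d)\,(1_\Lambda+1_{\Lambda'}).$$
Its class lies in the minus part. At a pair $(s,w)$ as in (12), its value is $2\lambda_0(\zeta)$ if $y$ is integral, and $0$ otherwise.

The group $\langle s\rangle$ fixes exactly two edges at the standard vertex, and acts freely on the others. In the double coset formula for $\operatorname{cor}\beta$ at $(s,w)$, the free orbits contribute nothing. The two fixed edges contribute the same multiple of $\lambda_0(\zeta)$ and of $\lambda_0(\zeta^{-1})$. So $\operatorname{cor}\beta=0$ by (12). By (10), $\beta$ lifts to an extension $\epsilon$, and we put $\xi_{\mathfrak p}=\xi[\epsilon]$. Every $W\in\mathcal W_{\mathfrak p}$ fixes $1_\Lambda$ and $1_{\Lambda'}$, hence fixes $\beta$. Thus (i) follows from (11).

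To prove (ii), fix an admissible $\delta=Q(w)$ and restrict to $\Omega\cong G_{\mathfrak p}/T_{\mathfrak p}$. If $T_{\mathfrak p}$ is nonsplit or $\delta$ is not integral at $\mathfrak p$, then $\beta$ becomes a coboundary by (12). The coefficient then vanishes by (11).

Otherwise let $\mathcal L\subset\mathcal T$ be the oriented axis of $T_{\mathfrak p}$. Send an oriented edge $\mathbf e$ to the function whose value at $gT_{\mathfrak p}$ is the signed multiplicity of $\mathbf e$ in $g\mathcal L$. This kills the image of $C^0$, and defines
$$\mathrm{ax}:\mathrm{St}\to C_c^\infty(\Omega).$$
The character $\lambda_0$ defines an extension of the trivial $T_{\mathfrak p}$-module $A$ by itself. Induce it compactly to $G_{\mathfrak p}$ and pull it back along $\mathrm{ax}$, obtaining $\epsilon'$.

The cocycle of $\epsilon'$ on $J$ takes the value $\pm\lambda_0(\zeta)$ at the pairs in (12). The sign is the same at the two diagonal vectors of $\Omega$, since passing between them reverses both the axis and the character. By (11) and (12),
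$$c(\xi_{\mathfrak p},\delta)=\pm2\,c(\xi[\epsilon'],\delta).$$

The last coefficient is computed by unfolding to $T^+$, evaluating functions at $w$, and capping with $\tau_w$. On chains this operation is defined, and natural, for coefficients compactly induced from any smooth $T_{\mathfrak p}$-module. It therefore commutes with connecting maps up to sign. It carries $\mathrm{ax}_*[M]$ to the fundamental class of
$$T^+\backslash\big(X_w\times\mathcal L\times\{gU^{\mathfrak p}:\phi^{\mathfrak p}(g^{-1}w)=1\}\big),$$
where the connecting map becomes cap product with $\lambda_0$. So the coefficient is, up to sign, the integral of $\lambda_0\cup\alpha$ over this union of $(r+1)$-tori. The computation in Lemma 2, with $E_{K,\mathfrak p}$ and $C_K/\operatorname{im}T_{\mathfrak p}$ in place of $E_K$ and $C_K$, gives (ii).

Q.E.D. Lemma 6

**Lemma 7.** *Suppose that $I(K)=0$ for all $K\in\mathcal K$. For all but finitely many $K_1\in\mathcal K$, there is a finite set $\mathcal F\subset\mathcal K\setminus\{K_1\}$ such that $I_{\mathfrak p}(K_1)=0$ for all but finitely many of the $\mathfrak p$ satisfying Lemma 1(i).*

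*Proof of Lemma 7.* Suppose that there are infinitely many exceptions. Choose $S$ so that the ring of $S$-integers is principal. Multiplying by squares and using the unit theorem, write the exceptions as $K_\delta$, with $\delta$ reduced and lying in a fixed compact subset of $\prod_{v\in S}F_v^\times$. Let $(\delta_v^*)$ be a limit point of this sequence, and take $n$ as in (3). Infinitely many of these $\delta$ are admissible. This fixes $\phi$, $N_0$ and $t_0$.

Only finitely many admissible elements integral outside $S$ have trace below a given bound. So we can choose an exception $K_1=K_{\delta_1}$, with $\delta_1$ reduced and admissible, which arises from no such element of trace at most $t_0$. Let $\mathcal F$ consist of the other fields arising from such elements of trace at most $\operatorname{Tr}\delta_1$.

Let $\mathfrak p\nmid N_0$ satisfy Lemma 1(i). By (1) and Lemma 6(ii), the fields in $\mathcal F$ contribute nothing to $\Theta(\xi_{\mathfrak p})$. In particular, this series has no term of exponent at most $t_0$. By Lemma 6(i) and Lemma 4(ii), it is zero. But by (3), its coefficient of $q^{\operatorname{Tr}\delta_1}$ is a unit times $I_{\mathfrak p}(K_1)$. So $K_1$ is not an exception after all.

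Q.E.D. Lemma 7

We can now finish the proof of the theorem, treating first the class group and then the units.

Let $\nu$ be the minimum of $\nu(K)$ on $\mathcal K$, attained at $K_0$, and suppose that $\nu\ge1$. By (2), choose $r$ characters modulo $\ell^{\nu+1}$, at new places, whose determinant on $E_{K_0}$ is a unit. Shrink $\mathcal K$ so that these places split. By Lemma 5, infinitely many $K_1\in\mathcal K$ have $\nu(K_1)=\nu$ and unit determinant. Now reduce the characters modulo $\ell^\nu$. Then $I$ vanishes on all of $\mathcal K$, so Lemma 7 applies to one of these $K_1$, with some set $\mathcal F$.

Choose $c\in C_{K_1,\lambda}$ whose image $\bar c$ in $C_{K_1}$ has order $\ell$. Put
$$\mathrm{Sel}=\{u\in T(F):u\in x^\ell T^c\text{ for some }x\in T(\mathbb A)\text{ with class in }\langle\bar c\rangle\}/T(F)^\ell.$$
The map $u\mapsto[x]$ gives an exact sequence
$$0\to E_{K_1}/E_{K_1}^\ell\to\mathrm{Sel}\to\langle\bar c\rangle\to0.$$
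Extend each of our $r$ characters from $T_v^c$ to $T_v$. Modulo $\ell$ they are independent on $\mathrm{Sel}$, which has dimension $r+1$. Let $a$ span their common kernel.

Take $\mathfrak p$ from Lemma 1 for this $c$ and $a$. Then $C_{K_1}/\operatorname{im}T_{\mathfrak p}$ has order $\ell^{\nu-1}$, and $E_{K_1,\mathfrak p}/E_{K_1,\mathfrak p}^\ell$ maps isomorphically onto $\mathrm{Sel}$. Since $\lambda_0(a)$ is a unit, the determinant in $I_{\mathfrak p}(K_1)$ is a unit. Thus
$$I_{\mathfrak p}(K_1)\doteq\ell^{\nu-1}\ne0\quad\text{in }\mathbb Z/\ell^\nu$$
for infinitely many such $\mathfrak p$, contradicting Lemma 7. Hence $\nu=0$.

Return to the characters $\lambda_1,\dots,\lambda_s$ of the theorem, and take $m=1$. Suppose that $1\le j\le s$, and that some $K_0$ has $\nu(K_0)=0$ with $\lambda_1,\dots,\lambda_{j-1}$ independent on $E_{K_0}$. By (2), complete these to a basis by characters $\mu_j,\dots,\mu_r$ at distinct new places, and shrink the family accordingly. Lemma 5 gives infinitely many $K_1$ with $\nu(K_1)=0$ on whose units these $r$ characters are independent.

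Consider now
$$\lambda=(\lambda_1,\dots,\lambda_j,\mu_{j+1},\dots,\mu_r),$$
and suppose that its invariant $I$ vanishes on the whole family. Choose one of these $K_1$ to which Lemma 7 applies. The map $\lambda$ has rank $r$ on $T^c$, and rank exactly $r-1$ on $E_{K_1}$. So $C_{K_1,\lambda}$ has order $\ell$. Let $c$ generate it, and let $a$ span the kernel of $\lambda$ on $E_{K_1}/E_{K_1}^\ell$.

For $\mathfrak p$ as in Lemma 1, the condition on $c$ makes $\lambda$ surjective on $E_{K_1,\mathfrak p}/E_{K_1,\mathfrak p}^\ell$. Its kernel there is spanned by $a$, and $\lambda_0(a)\ne0$. So $I_{\mathfrak p}(K_1)\ne0$, again contradicting Lemma 7. Hence some $K$ has $\nu(K)=0$ with $\lambda_1,\dots,\lambda_j$ independent on $E_K$.

By induction we reach $j=s$. A last application of (2) and Lemma 5 gives infinitely many such fields.

Q.E.D. Theorem 1

*Proof of Corollary 1.* This is the case $s=0$.

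Q.E.D.

*Proof of Corollary 2.* Write $n=2^ad$ with $d$ odd. Suppose that some totally real field of degree $d$ has class number prime to $\ell$. Apply Corollary 1 with all real places split $a-1$ times, and then once with the desired signature. For any $d$, this covers all but finitely many $\ell$.

For $d=1$ we start from $\mathbb Q$. For odd $d$ with $3\le d\le17$, there is a prime $p\le103$ with $p\equiv1\pmod{2d}$. The field $\mathbb Q(\zeta_p)^+$ has class number one for $p\le151$ [M]. So do its subfields, because $p$ is totally ramified.

Q.E.D.

*Proof of Corollary 3.* Consider the following three conditions on a number field:

- $\ell$ splits completely;
- the class number is prime to $\ell$;
- a unit which is an $\ell$th power at every place above $\ell$ is a global $\ell$th power.

Together they imply $\ell$-rationality [Gra, IV.3], and they hold for $\mathbb Q$. Suppose that they hold for a totally real $F$. Apply Theorem 1 with all places above $\ell$ split, with $s=r$, and with nontrivial characters of $T_v^c=\mathbb Z_\ell^\times$ at $r$ of these places. The units of $K$ modulo $\ell$th powers are the direct sum of their plus part, which comes from $F$, and $E_K/E_K^\ell$. So the three conditions hold for $K$. Iterate as in Corollary 2.

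Q.E.D.

*Proof of Corollary 4.* Lecouturier and Maire [L-M] prove this bound provided that one such field exists. Theorem 1 supplies one: take $F=\mathbb Q$, $r=s=1$, and a nontrivial character of $\mathbb Z_p^\times$.

Q.E.D.

**Remark 1.** Several ingredients have precedents. For real quadratic fields, $I(K)$ is the quantity studied in [L-M]. The passage from modular symbols to products of weight one Eisenstein series appears in [B-G] and [Br]. Applying Sturm's bound after restriction to the diagonal is an idea of Takai, also used in [Ho]. Lemma 5 is an analogue of the theorems of [O-S] and [Bru] on forms supported on finitely many square classes.

**Remark 2.** The invariant $I_{\mathfrak p}$ is a regulator of the kind introduced by Gross [Gro], and cycles on $X\times\mathcal T$ were used by Darmon [Da]. The cocycle $\beta$ is modeled on Venkatesh's derived Hecke operators [V]. The primes in Lemma 1 are chosen as in the methods of Kolyvagin and of Taylor and Wiles. The main new step is Lemma 6(i), which makes the Sturm bound uniform in these primes.

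## 3. EXAMPLES

**Example 1.** Let $F=\mathbb Q$, $r=0$, $\ell=3$ and $m=1$. The field $K=\mathbb Q(\sqrt{-23})$ has class number $3$, so $I(K)=0$. The prime $13$ splits into nonprincipal ideals, and the cube of one of them is generated by $\pi=37+6\sqrt{-23}$. Modulo the other, $\pi\equiv74\equiv9$, which is not a cube modulo $13$. Since $\pi/\bar\pi=\pi^2/13^3$, we have $I_{13}(K)\ne0$. Thus the secondary invariant detects a field on which $I$ vanishes.

**Example 2.** Let $F=\mathbb Q(\sqrt5)$, which has class number one. For every odd $\ell$ and every $x$, there are infinitely many quartic fields $K\supset F$ with two real places and class number prime to $\ell$, in which all primes of $F$ of norm below $x$ split. One may equally require all these primes to be inert, or all to ramify. No initial example has to be computed.

## 4. CONCLUDING REMARKS

Corollary 1 fails for $\ell=2$, since by genus theory one can force $h_K/h_F$ to be even by prescribing enough ramified primes.

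For odd $\ell$, the Cohen–Lenstra–Martinet heuristics predict that the fields in Corollary 1 have positive density, and the argument here does not prove this. It also treats one prime $\ell$ at a time. Finally, it needs $F$ to be totally real, because it relies on the finiteness of the set of totally positive lattice elements of bounded trace. Base fields with a complex place remain open.
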